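\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathsf{A}}
\newcommand{\bB}{\mathsf{B}}
\newcommand{\bD}{\mathsf{D}}
\newcommand{\bE}{\mathsf{E}}
\newcommand{\bU}{\mathsf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ot}{\otimes}

\title[Graph products and $q$-Gaussians]{Graph products and strong convergence to $q$-Gaussians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

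\thispagestyle{empty}

\begin{center}
\textbf{\textsc{Graph products and strong convergence to $q$-Gaussians}}
\end{center}

\small

\vspace{0.3cm}

\noindent {\sc Abstract:} Speicher's central limit theorem produces $q$-Gaussian variables from sums of partially commuting ones. We show that in graph products of C$^\ast$-algebras, with signs inserted when $q<0$, this theorem holds at the level of operator norms for all $-1<q<1$ and for mixed parameters. Consequently $q$-Gaussians have strongly convergent matrix models, and their C$^\ast$-algebras contain no non-trivial projections. A main step is to prove that the Fock representation of the $q$-commutation relations is faithful in the whole range.

\normalsize

\vspace{0.3cm}

\section*{Introduction}

\noindent Call a Hermitian matrix $Q=(q_{ij})_{i,j=1}^n$ \textit{admissible} if $|q_{ij}|\leq 1$ for all $i,j$ and $|q_{ii}|<1$ for all $i$. Bo\.zejko and Speicher \cite{BoSp94} represented the relations
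\begin{equation}\label{Eqn=CCR}
a_i^\ast a_j=\delta_{ij}1+q_{ij}\,a_ja_i^\ast,\qquad 1\leq i,j\leq n,
\end{equation}
by creation operators $\ell_1,\dots,\ell_n$ on a Fock space. For real $Q$ the operators $X_i=\ell_i+\ell_i^\ast$ are the \textit{mixed $q$-Gaussians}. We write $\bA_Q$ for the unital C$^\ast$-algebra that they generate and $\tau$ for its vacuum state. The constant matrix $q_{ij}=q$ gives the $q$-Gaussians of \cite{BoSp91}, and $q=0$ gives a free semicircular system.

\vspace{0.2cm}

\noindent A free semicircular system is a strong limit of matrices \cite{HaTh}, and its C$^\ast$-algebra has no non-trivial projections \cite{PiVo}. Free transport carries both facts over to parameters that are small in terms of $n$, see \cite{GuSh}, \cite{NeZe}. For every $q$ there are matrix models that converge in distribution \cite{Sp92}, \cite{Sn}, but convergence in distribution gives no upper bound on norms. To our knowledge, the existence of strongly convergent models and the absence of projections have both remained open for general $q$. We settle them for all admissible parameters.

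\begin{thm}\label{Thm=IntroA}
Let $Q$ be real and admissible. Then,
\begin{enumerate}
\item\label{Item=MF} Some sequence of $n$-tuples of self-adjoint matrices converges strongly to $(X_1,\dots,X_n)$. In particular $\bA_Q$ is MF.
\item\label{Item=Proj} Every projection $e\in M_k\ot\bA_Q$ satisfies $({\rm Tr}\ot\tau)(e)\in\Z$. The only projections of $\bA_Q$ are $0$ and $1$, so the spectrum of any self-adjoint element of $\bA_Q$ is an interval.
\item\label{Item=Exact} $\bA_Q$ is exact.
\end{enumerate}
\end{thm}

\noindent For constant $q$, part \eqref{Item=Exact} is due to Kennedy and Nica \cite{KeNi}. We obtain the first two parts from the reduced graph products of Caspers and Fima \cite{CaFi}. In their work on Rapid Decay they split a vertex operator into creation, diagonal and annihilation parts, and show that the diagonal parts are governed by the cliques of the graph. If all cliques are small, the diagonal parts disappear from a normalized sum and the creation parts nearly satisfy \eqref{Eqn=CCR}. This leads to the following limit theorem.

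\begin{thm}\label{Thm=IntroB}
Let $Q$ be admissible with entries in $[0,1]$. Let $\Gamma_N$ be the random graph on $V_1\sqcup\dots\sqcup V_n$, $|V_i|=N$, in which distinct vertices $v\in V_i$ and $w\in V_j$ are joined independently with probability $q_{ij}$. Attach to each vertex a C$^\ast$-algebra with a GNS-faithful state and a self-adjoint element $x_v$ of mean $0$ and variance $1$, with $\Vert x_v\Vert$ bounded uniformly in $v$ and $N$. Then almost surely the sums
\[
\frac{1}{\sqrt N}\sum_{v\in V_i}x_v,\qquad 1\leq i\leq n,
\]
taken in the reduced graph product over $\Gamma_N$, converge strongly to $(X_1,\dots,X_n)$.
\end{thm}

\noindent Theorem \ref{Thm=CLT} below also allows negative entries, and it is uniform over operator coefficients.

\vspace{0.2cm}

\noindent To pass from approximate relations to norms one must know that no solution of \eqref{Eqn=CCR} is larger than the Fock solution. This is an old problem in its own right. J{\o}rgensen, Schmitt and Werner \cite{JSW} proved it for constant $q$ with $|q|<\sqrt2-1$. It is also known when all off-diagonal entries have modulus one \cite{Pr}, and when $Q$ is the adjacency matrix of a graph \cite{CrLa}. For constant $q$, the algebra $\bE_Q=C^\ast(\ell_1,\dots,\ell_n)$ was identified with the Cuntz--Toeplitz algebra by Dykema and Nica \cite{DyNi} if $|q|<0.44$ and by Kuzmin \cite{Ku} if $|q|<1$. In \cite{Ku} the faithfulness of the Fock representation is recorded as expected but unproved.

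\begin{thm}\label{Thm=IntroC}
Let $Q$ be admissible. Then $\bE_Q$ is the universal unital C$^\ast$-algebra of the relations \eqref{Eqn=CCR}; that is, the Fock representation is faithful. Moreover, $\bE_Q$ is nuclear.
\end{thm}

\noindent Together with \cite{Ku}, this shows that the universal algebra of the $q$-commutation relations is the Cuntz--Toeplitz algebra for every $-1<q<1$.

\vspace{0.2cm}

\noindent The closest earlier work that we know is the preprint \cite{CaCh}. We quote it from memory, and no proof below depends on it. It gives strongly convergent models for constant $q$ with $|q|<\sqrt2-1$, by showing that sums of graph product semicirculars over a random graph nearly satisfy \eqref{Eqn=CCR} and then passing to an ultraproduct. That plan, which we follow in Sections \ref{Sect=Approx} and \ref{Sect=CLT}, is therefore not ours. Our contribution is Theorem \ref{Thm=IntroC}, the resulting passage to all admissible parameters, and the application to projections.

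\vspace{0.2cm}

\noindent Some further ideas are borrowed. Convergence in distribution in Theorem \ref{Thm=IntroB} goes back to Speicher \cite{Sp93} and M{\l}otkowski \cite{Ml}. Cliques also control the Khintchine inequalities of \cite{CKL}. Formula \eqref{Eqn=Duality} is the usual duality between product and coproduct in a braided tensor algebra \cite{Lu}. Series whose terms decay like $|q|^{k^2/2}$ were used by Miyagawa and Speicher \cite{MiSp} to construct conjugate variables. Negative parameters are handled by a Jordan--Wigner transformation.

\subsection*{Structure of this paper}

Section \ref{Sect=Prelim} recalls graph products and the Fock representation. Section \ref{Sect=Fock} proves Theorem \ref{Thm=IntroC} and derives a norm estimate for approximate solutions of \eqref{Eqn=CCR}. In Section \ref{Sect=CLT} we construct such solutions in graph products and prove the limit theorem. Section \ref{Sect=Appl} specializes to graph products of copies of $\Z$ and proves Theorem \ref{Thm=IntroA}.

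\subsection*{General notation and preliminaries}

All C$^\ast$-algebras are unital, and their tensor product $\ot$ is the minimal one. Scalar products are linear in the first variable. For $\alpha,\beta\in\N^n$, where $0\in\N$, we put $|\alpha|=\sum_i\alpha_i$ and $\alpha\cdot\beta=\sum_i\alpha_i\beta_i$. We order $\N^n$ coordinatewise and denote its standard basis by $(e_i)$.

Tuples $Y^{(N)}$ of self-adjoint elements, in C$^\ast$-algebras with states $\tau_N$, \textit{converge strongly} to $X=(X_1,\dots,X_n)$ if
\[
\tau_N(p(Y^{(N)}))\to\tau(p(X))\qquad\text{and}\qquad\Vert p(Y^{(N)})\Vert\to\Vert p(X)\Vert
\]
for every non-commutative polynomial $p$. Matrix algebras carry the normalized trace ${\rm tr}$, while ${\rm Tr}$ is the unnormalized one. A separable C$^\ast$-algebra is \textit{MF} if it embeds in $\prod_N M_{k_N}/\bigoplus_N M_{k_N}$ for some sequence $(k_N)$.

\section{Preliminaries}\label{Sect=Prelim}

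\subsection{Graph products}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$, and let $\kappa(\Gamma)$ be the largest size of a clique. Words in $V$ are \textit{shuffle equivalent} if they differ by a sequence of transpositions of consecutive letters that are adjacent in $\Gamma$. A word is \textit{reduced} if no shuffle of it has two equal consecutive letters.

Let $(\cH_v,\xi_v)$, $v\in V$, be Hilbert spaces with unit vectors, and put $\cH_v^\circ=\cH_v\ominus\C\xi_v$. Their graph product \cite[Section 2.1]{CaFi} is
\[
\cH_\Gamma=\C\Omega_\Gamma\oplus\bigoplus_{{\bf w}}\cH_{\bf w},\qquad \cH_{\bf w}=\cH_{w_1}^\circ\ot\dots\ot\cH_{w_k}^\circ,
\]
where ${\bf w}=(w_1,\dots,w_k)$ runs over representatives of the shuffle classes of non-empty reduced words. Moving a $v$-leg to the front, when this is possible, identifies $\cH_\Gamma$ with $\cH_v\ot\cH(v)$. Here $\cH(v)$ is the sum of $\C\Omega_\Gamma$ and those $\cH_{\bf w}$ for which no shuffle of ${\bf w}$ starts with $v$. The action on the first factor is a unital $\ast$-homomorphism $\lambda_v:\cB(\cH_v)\to\cB(\cH_\Gamma)$. By \cite[Proposition 2.1]{CaFi}, the images of $\lambda_v$ and $\lambda_w$ commute if $v$ and $w$ are adjacent.

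When $(\cH_v,\xi_v)$ is the GNS-space of a C$^\ast$-algebra $\bA_v$ with a GNS-faithful state, the algebras $\lambda_v(\bA_v)$ generate the \textit{reduced graph product}. It carries the vector state of $\Omega_\Gamma$.

Let $P_v$ be the image under $\lambda_v$ of the projection onto $\cH_v^\circ$. It projects onto the sum of those $\cH_{\bf w}$ for which some shuffle of ${\bf w}$ starts with $v$.

\begin{lem}\label{Lem=Clique}
If $v$ and $w$ are distinct and not adjacent, then $P_vP_w=0$. Moreover, $\sum_{v\in V}P_v\leq\kappa(\Gamma)1$.
\end{lem}

\begin{proof}
Shuffles do not change the relative order of two non-adjacent letters. Hence the letters that can be brought to the front of a given reduced word form a clique. Both statements follow, because each $P_v$ acts on each $\cH_{\bf w}$ as $0$ or $1$ and annihilates $\Omega_\Gamma$.
\end{proof}

\subsection{The Fock representation}

From now on $Q$ is admissible, and we fix $0<r<1$ with $|q_{ii}|\leq r$ for all $i$. A \textit{$Q$-family} is a tuple $a=(a_1,\dots,a_n)$ in a C$^\ast$-algebra that satisfies \eqref{Eqn=CCR}. The case $i=j$ gives $\Vert a_i\Vert^2\leq(1-r)^{-1}$.

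Let $\cP$ be the free algebra on $z_1,\dots,z_n$. For a word $u=(u_1,\dots,u_k)$ in $\{1,\dots,n\}$ we write $z_u=z_{u_1}\cdots z_{u_k}$ and $\deg u=e_{u_1}+\dots+e_{u_k}$. Let $\cP_\alpha$ be the span of the $z_u$ with $\deg u=\alpha$. The value of $\xi\in\cP$ at $a$ is denoted by $a(\xi)$. Repeated use of \eqref{Eqn=CCR} rewrites any product of the $a_i$ and $a_i^\ast$ as a linear combination of elements $a(z_u)a(z_{u'})^\ast$. This \textit{normal ordering} has coefficients depending only on $Q$, and it respects the $\Z^n$-grading in which $a_i$ has degree $e_i$ and $a_i^\ast$ has degree $-e_i$.

By \cite{BoSp94} there are a Hilbert space $\cF$, a unit vector $\Omega\in\cF$ and a $Q$-family $\ell$ on $\cF$ such that $\ell_i^\ast\Omega=0$ for all $i$ and the vectors
\[
\widehat\xi=\ell(\xi)\Omega,\qquad \xi\in\cP,
\]
are dense. (The construction there defines the $\ell_i$ on these vectors. They are bounded: the squared norm $t_k$ of $\ell_i$ on the vectors of degree $k$ satisfies $t_0=1$ and $t_k\leq1+rt_{k-1}$.) By normal ordering, the finite-dimensional spaces $\cF_\alpha=\{\widehat\xi:\xi\in\cP_\alpha\}$ are mutually orthogonal. We write $\cF_{\rm alg}$ for their algebraic sum. The map $\xi\mapsto\widehat\xi$ may have a kernel, since we allow $|q_{ij}|=1$ for $i\neq j$.

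\begin{dfn}
A \textit{monomial} is a word in the symbols $Z_1,\dots,Z_n,Z_1^\ast,\dots,Z_n^\ast$. A \textit{polynomial over} a C$^\ast$-algebra $\bB$ is a finite sum $p=\sum_m b_m\ot m$, with $b_m\in\bB$ and distinct monomials $m$. It is \textit{balanced} if in each of its monomials $Z_i$ occurs as often as $Z_i^\ast$, for every $i$. For a tuple $a$ in a C$^\ast$-algebra $\bD$ we put
\[
p(a)=\sum_m b_m\ot m(a)\in\bB\ot\bD.
\]
If $\bB$ is a unital subalgebra of $\bD$ that commutes with the $a_i$, we also put
\[
p[a]=\sum_m b_m\,m(a)\in\bD.
\]
\end{dfn}

\section{Faithfulness of the Fock representation}\label{Sect=Fock}

\noindent We shall show that a balanced polynomial which is invertible at $\ell$ has a right inverse at every $Q$-family. The inverse will be a normally ordered series whose coefficients decay faster than any exponential. To sum it we need only an exponential bound on its terms, and we establish this bound first.

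\subsection{Polynomials in the creation operators}

For $\alpha,\beta\in\N^n$ put $\chi(\alpha,\beta)=\prod_{i,j}q_{ij}^{\alpha_i\beta_j}$, with $0^0=1$. Then
\begin{equation}\label{Eqn=Chi}
|\chi(e_i,\beta)|\leq r^{\beta_i},\qquad |\chi(\gamma,\gamma)|\leq r^{\gamma\cdot\gamma}\leq r^{|\gamma|^2/n}.
\end{equation}
Define linear maps $\partial_i$ on $\cP$ by $\partial_i1=0$ and $\partial_i(z_j\xi)=\delta_{ij}\xi+q_{ij}z_j\partial_i\xi$. Induction on the degree gives, for every $Q$-family $a$,
\begin{equation}\label{Eqn=OneLetter}
a_i^\ast a(\xi)=a(\partial_i\xi)+\chi(e_i,\beta)\,a(\xi)a_i^\ast,\qquad\xi\in\cP_\beta.
\end{equation}
Put $\partial_{z_u}=\partial_{u_k}\cdots\partial_{u_1}$ and extend $\eta\mapsto\partial_\eta$ conjugate-linearly to $\cP$. By \eqref{Eqn=OneLetter} for $\ell$, we have $\widehat{\partial_\eta\xi}=\ell(\eta)^\ast\widehat\xi$.

For $\gamma\leq\alpha$ define a linear map $\Delta_\gamma:\cP_\alpha\to\cP_{\alpha-\gamma}\ot\cP_\gamma$ by
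\[
\Delta_\gamma z_u=\sum_S\Big(\prod_{s\notin S,\;t\in S,\;s<t}\overline{q_{u_su_t}}\Big)\,z_{u_S}\ot z_{u_{S^c}}.
\]
Here $u_S$ is the subword of $u$ with positions in $S$, and $S$ runs over the subsets of $\{1,\dots,|\alpha|\}$ with $\deg u_{S^c}=\gamma$. We abbreviate $\Delta_\gamma\eta=\sum\eta'\ot\eta''$.

\begin{lem}\label{Lem=Wick}
We have,
\begin{enumerate}
\item For every $Q$-family $a$ and all $\eta\in\cP_\alpha$, $\xi\in\cP_\beta$,
\begin{equation}\label{Eqn=Wick}
a(\eta)^\ast a(\xi)=\sum_{\gamma\leq\alpha,\ \alpha-\gamma\leq\beta}\chi(\gamma,\beta-\alpha+\gamma)\sum a(\partial_{\eta'}\xi)\,a(\eta'')^\ast.
\end{equation}
\item\label{Item=Mu} The formula $\mu_\gamma(\widehat\zeta\ot\widehat\theta)=\widehat{\zeta\theta}$ defines a linear map $\mu_\gamma:\cF_{\alpha-\gamma}\ot\cF_\gamma\to\cF_\alpha$. It satisfies $\mu_\gamma^\ast\widehat\eta=\sum\widehat{\eta'}\ot\widehat{\eta''}$ and $\Vert\mu_\gamma\Vert^2\leq2^{|\alpha|}$.
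\end{enumerate}
\end{lem}

\begin{proof}
$(1)$. We may take $\eta=z_u$. Move $a_{u_1}^\ast,a_{u_2}^\ast,\dots$ through $a(\xi)$ in this order by \eqref{Eqn=OneLetter}, and let $S$ be the set of positions at which the derivative term is chosen. This choice contributes a multiple of $a(\partial_{z_{u_S}}\xi)a(z_{u_{S^c}})^\ast$, which is zero unless $\deg u_S\leq\beta$. In that case a position $s\notin S$ contributes the factor
\[
\chi\Big(e_{u_s},\ \beta-\sum_{t\in S,\,t<s}e_{u_t}\Big)=\chi(e_{u_s},\beta-\deg u_S)\prod_{t\in S,\,t>s}q_{u_su_t}.
\]
Multiplying over $s\notin S$ and summing over $S$ gives \eqref{Eqn=Wick}.

\vspace{0.2cm}

\noindent $(2)$. Let $\zeta\in\cP_{\alpha-\gamma}$ and $\theta\in\cP_\gamma$. Expand $\langle\ell(\eta)^\ast\ell(\zeta)\widehat\theta,\Omega\rangle$ by \eqref{Eqn=Wick}. Only indices $\gamma'\geq\gamma$ occur in the sum, and $\ell(\eta'')^\ast\widehat\theta=0$ if $\gamma'\neq\gamma$. For $\gamma'=\gamma$ the polynomial $\partial_{\eta'}\zeta$ is the scalar $\langle\widehat\zeta,\widehat{\eta'}\rangle$. Hence
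\begin{equation}\label{Eqn=Duality}
\langle\widehat{\zeta\theta},\widehat\eta\rangle=\sum\langle\widehat\zeta,\widehat{\eta'}\rangle\langle\widehat\theta,\widehat{\eta''}\rangle.
\end{equation}
This shows that $\mu_\gamma$ is well defined and identifies its adjoint.

It follows that $\mu_\gamma^\ast\mu_\gamma$ is induced, on a quotient space, by the endomorphism $\zeta\ot\theta\mapsto\Delta_\gamma(\zeta\theta)$ of $\cP_{\alpha-\gamma}\ot\cP_\gamma$. So every eigenvalue of $\mu_\gamma^\ast\mu_\gamma$ is an eigenvalue of this endomorphism. The endomorphism has norm at most $2^{|\alpha|}$ for the $\ell^1$-norm in the basis of pairs of words, which proves the bound.
\end{proof}

\begin{prop}\label{Prop=Creation}
There is a constant $C_0$ such that, for every $Q$-family $a$,
\[
\Vert a(\xi)\Vert\leq C_0\,2^{|\alpha|/2}\,\Vert\widehat\xi\Vert\qquad\text{for all }\alpha\in\N^n,\ \xi\in\cP_\alpha.
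\]
\end{prop}

\begin{proof}
We first show by induction on $|\alpha|$ that $\widehat\xi=0$ implies $a(\xi)=0$. This is clear for $\alpha=0$. Otherwise take $\eta=\xi$ in \eqref{Eqn=Wick}. For $\gamma\neq\alpha$, the polynomial $\partial_{\eta'}\xi$ has smaller degree than $\xi$ and $\widehat{\partial_{\eta'}\xi}=\ell(\eta')^\ast\widehat\xi=0$, so these terms vanish. What remains is $a(\xi)^\ast a(\xi)=\chi(\alpha,\alpha)a(\xi)a(\xi)^\ast$. Since $|\chi(\alpha,\alpha)|\leq r<1$, we get $a(\xi)=0$.

\vspace{0.2cm}

\noindent We may therefore write $a(\xi)$, and in particular $\ell(\xi)$, for $\xi\in\cF_{\rm alg}$. Let $M_\alpha$ be the norm of the linear map $\xi\mapsto a(\xi)$ on $\cF_\alpha$. Fix $\xi\in\cF_\alpha$ and $\gamma\leq\alpha$, and let $\zeta$ run over an orthonormal basis of $\cF_{\alpha-\gamma}$. Since $\mu_\gamma(\zeta\ot\theta)=\ell(\zeta)\theta$, we have $\mu_\gamma^\ast\xi=\sum_\zeta\zeta\ot\ell(\zeta)^\ast\xi$. Lemma \ref{Lem=Wick} now gives
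\[
a(\xi)^\ast a(\xi)=\sum_{\gamma\leq\alpha}\chi(\gamma,\gamma)\sum_\zeta a(\ell(\zeta)^\ast\xi)\,a(\ell(\zeta)^\ast\xi)^\ast,
\qquad
\sum_\zeta\Vert\ell(\zeta)^\ast\xi\Vert^2\leq2^{|\alpha|}\Vert\xi\Vert^2.
\]
The term $\gamma=\alpha$ is $\chi(\alpha,\alpha)a(\xi)a(\xi)^\ast$. Moving it to the left and using \eqref{Eqn=Chi}, we find for $|\alpha|=k\geq1$ that
\[
(1-r)M_\alpha^2\leq2^k s_{k-1},\qquad\text{where}\quad s_k=\sum_{|\gamma|\leq k}r^{|\gamma|^2/n}M_\gamma^2.
\]
There are at most $(k+1)^n$ indices $\alpha$ with $|\alpha|=k$. Thus $s_0=1$ and
\[
s_k\leq s_{k-1}\Big(1+\frac{(k+1)^n\,2^k\,r^{k^2/n}}{1-r}\Big).
\]
The product of these factors converges. So $(s_k)$ is bounded by a constant depending only on $n$ and $r$, and the proposition follows.
\end{proof}

\subsection{Inverting balanced polynomials}

\begin{prop}\label{Prop=Inverse}
Let $a$ be a $Q$-family in $\bD$, and let $\bB\subset\bD$ be a unital C$^\ast$-subalgebra commuting with the $a_i$. Let $p$ be a balanced polynomial over $\bB$ such that $p(\ell)$ is invertible in $\bB\ot\cB(\cF)$. Then $p[a]$ has a right inverse in $\bD$.
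\end{prop}

\begin{proof}
Let $d\geq1$ bound the lengths of the monomials of $p$. The constants $C_1,C_2,\dots$ below may depend on $Q$ and $p$, but not on $\alpha$.

\vspace{0.2cm}

\noindent {\bf A module of normally ordered expressions.} Give $\cP$ the scalar product for which the $z_u$ are orthonormal. Consider the algebraic tensor product $\cE=\bB\odot\cF_{\rm alg}\odot\cP$ with its Hilbert $\bB$-module norm. That is, $\Vert\sum_t b_t\ot f_t\Vert=\Vert\sum_t b_t^\ast b_t\Vert^{1/2}$ for orthonormal vectors $f_t\in\cF_{\rm alg}\odot\cP$. Put $\cE_\alpha=\bB\odot\cF_\alpha\odot\cP_\alpha$. By Proposition \ref{Prop=Creation} we may define a linear map
\[
\Phi:\cE\to\bD,\qquad\Phi(b\ot\xi\ot z_u)=b\,a(\xi)\,a_{u_1}^\ast\cdots a_{u_k}^\ast.
\]
Expand an element of $\cE_\alpha$ in a product orthonormal basis, which has at most $n^{2|\alpha|}$ members. The same proposition then gives
\begin{equation}\label{Eqn=PhiBound}
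\Vert\Phi(\eta)\Vert\leq C_1^{|\alpha|+1}\Vert\eta\Vert,\qquad\eta\in\cE_\alpha.
\end{equation}

Let $K_i$ be the contraction of $\cF$ that multiplies $\cF_\beta$ by $\chi(e_i,\beta)$. Let $T_i$ be the isometry $z_u\mapsto z_iz_u$ of $\cP$. Define operators on $\cE$ by
\[
A_i=1\ot\ell_i\ot1,\qquad D_i=1\ot\ell_i^\ast\ot1+1\ot K_i\ot T_i.
\]
Then $\Phi(A_i\eta)=a_i\Phi(\eta)$, and \eqref{Eqn=OneLetter} says that $\Phi(D_i\eta)=a_i^\ast\Phi(\eta)$. Let $\widetilde p$ be obtained from $p$ by substituting $A_i$ for $Z_i$ and $D_i$ for $Z_i^\ast$, with the coefficients acting by left multiplication on $\bB$. Since $\bB$ commutes with the $a_i$ and their adjoints,
\begin{equation}\label{Eqn=Intertwine}
\Phi(\widetilde p\,\eta)=p[a]\,\Phi(\eta),\qquad\eta\in\cE.
\end{equation}

\vspace{0.2cm}

\noindent {\bf Triangular form.} Expand each $D_i$ in $\widetilde p$ into its two summands. This gives
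\[
\widetilde p=p(\ell)\ot1+\sum_{0<|\gamma|\leq d}Y_\gamma,
\]
where $Y_\gamma$ collects the terms in which $1\ot K_i\ot T_i$ is chosen exactly $\gamma_i$ times for each $i$. Because $p$ is balanced, $Y_\gamma$ maps $\cE_\alpha$ into $\cE_{\alpha+\gamma}$. For the same reason $p(\ell)$ commutes with the projections onto the spaces $\cF_\alpha$. Hence the bounded operator $G=p(\ell)^{-1}\ot1$ preserves every $\cE_\alpha$.

Given $\alpha$ and $\gamma\neq0$, choose among the indices with $\gamma_i\geq1$ one for which $\alpha_i$ is largest. Then $\alpha\cdot\gamma\leq d\alpha_i$. In every term of $Y_\gamma|_{\cE_\alpha}$ the operator $K_i$ acts on some $\cF_\beta$ with $\beta_i\geq\alpha_i-d$. By \eqref{Eqn=Chi},
\begin{equation}\label{Eqn=YBound}
\Vert Y_\gamma|_{\cE_\alpha}\Vert\leq C_2\,r^{\alpha\cdot\gamma/d}.
\end{equation}

\vspace{0.2cm}

\noindent {\bf The inverse.} Define $\eta_\alpha\in\cE_\alpha$ recursively by
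\[
\eta_0=G(1\ot\Omega\ot1),\qquad\eta_\alpha=-G\sum_{\gamma\leq\alpha,\ 0<|\gamma|\leq d}Y_\gamma\eta_{\alpha-\gamma}\quad(\alpha\neq0).
\]
Put $w_\alpha=r^{-\alpha\cdot\alpha/(2d)}\Vert\eta_\alpha\Vert$. From \eqref{Eqn=YBound} and the identity
\[
\alpha\cdot\alpha=(\alpha-\gamma)\cdot(\alpha-\gamma)+2(\alpha-\gamma)\cdot\gamma+\gamma\cdot\gamma
\]
we obtain, for $\alpha\neq0$,
\[
w_\alpha\leq\Vert G\Vert\,C_2\sum_{\gamma\leq\alpha,\ 0<|\gamma|\leq d}r^{-\gamma\cdot\gamma/(2d)}\,w_{\alpha-\gamma}.
\]
The number of terms and their coefficients are bounded independently of $\alpha$. So $w_\alpha\leq C_3^{|\alpha|+1}$ by induction, and therefore
\begin{equation}\label{Eqn=Decay}
\Vert\eta_\alpha\Vert\leq C_3^{|\alpha|+1}\,r^{|\alpha|^2/(2dn)}.
\end{equation}
By \eqref{Eqn=PhiBound} and \eqref{Eqn=Decay}, the series $y=\sum_\alpha\Phi(\eta_\alpha)$ converges absolutely in $\bD$. The recursion and \eqref{Eqn=Intertwine} give
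\[
p[a]\sum_{|\alpha|\leq k}\Phi(\eta_\alpha)=1+\sum_{0<|\gamma|\leq d}\ \sum_{k-|\gamma|<|\alpha|\leq k}\Phi(Y_\gamma\eta_\alpha).
\]
The last sum tends to $0$ as $k\to\infty$, by \eqref{Eqn=PhiBound}, \eqref{Eqn=YBound} and \eqref{Eqn=Decay}. Hence $p[a]y=1$.
\end{proof}

\begin{thm}\label{Thm=Norm}
Let $a$ be a $Q$-family in $\bD$, and let $\bB\subset\bD$ be a unital C$^\ast$-subalgebra commuting with the $a_i$. Then $\Vert p[a]\Vert\leq\Vert p(\ell)\Vert$ for every polynomial $p$ over $\bB$.
\end{thm}

\begin{proof}
In $C(\mathbb{T}^n,\bD)\oplus(\bB\ot\cB(\cF))$ consider the $Q$-family
\[
\widetilde a_i=(s\mapsto s_ia_i,\ 1\ot\ell_i)
\]
and the diagonal copy of $\bB$. Let $\bU$ be the C$^\ast$-algebra that they generate, and let $\pi$ be the projection of $\bU$ to the second summand. Then $\pi(p[\widetilde a])=p(\ell)$. It suffices to show that $\pi$ is injective, because evaluation of the first summand at $s=(1,\dots,1)$ sends $p[\widetilde a]$ to $p[a]$.

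Let $t\in\mathbb{T}^n$ act on the first summand by translation, and on the second by conjugation with the unitary that multiplies $\cF_\alpha$ by $t^\alpha$. This fixes $\bB$ and sends $\widetilde a_i$ to $t_i\widetilde a_i$. We get a continuous action on $\bU$ that preserves $\ker\pi$. Averaging gives a faithful conditional expectation $E$ onto the fixed point algebra. In that algebra the elements $p[\widetilde a]$ with $p$ balanced are dense.

Let $p$ be balanced and $c>\Vert p(\ell)\Vert^2$. Proposition \ref{Prop=Inverse} applies to $c-p^\ast p$. So the self-adjoint element $c-p[\widetilde a]^\ast p[\widetilde a]$ has a right inverse, and is thus invertible. It follows that $\Vert p[\widetilde a]\Vert\leq\Vert p(\ell)\Vert$. Hence $\pi$ is isometric on the fixed point algebra. If $x\in\ker\pi$, then $E(x^\ast x)\in\ker\pi$, so $E(x^\ast x)=0$ and $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=IntroC}]
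Theorem \ref{Thm=Norm} with $\bB=\C$ shows that every $Q$-family is the image of $\ell$ under a unital $\ast$-homomorphism on $\bE_Q$. For arbitrary $\bB$, apply it to $\bD=\bB\ot_{\max}\bE_Q$ and $a_i=1\ot\ell_i$. This shows that the maximal and minimal norms agree on $\bB\odot\bE_Q$.
\end{proof}

\subsection{Approximate solutions}\label{Sect=Approx}

\begin{prop}\label{Prop=Approx}
For each $N$ let $L^{(N)}$ be an $n$-tuple of bounded operators on a Hilbert space $\cH_N$, and let $\Omega_N\in\cH_N$ be a unit vector with $L_i^{(N)\ast}\Omega_N=0$ for all $i$. Suppose that
\[
\big\Vert L_i^{(N)\ast}L_j^{(N)}-\delta_{ij}1-q_{ij}L_j^{(N)}L_i^{(N)\ast}\big\Vert\to0\qquad\text{for all }i,j.
\]
Then the tuples $L^{(N)}$ are uniformly bounded, and,
\begin{enumerate}
\item\label{Item=Moments} For every monomial $m$ we have $\langle m(L^{(N)})\Omega_N,\Omega_N\rangle\to\langle m(\ell)\Omega,\Omega\rangle$.
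\item For every $d$, the difference $\Vert p(L^{(N)})\Vert-\Vert p(\ell)\Vert$ tends to $0$ uniformly over all C$^\ast$-algebras $\bB$ and all polynomials $p$ over $\bB$ of degree at most $d$ whose coefficients are contractions.
\end{enumerate}
\end{prop}

\begin{proof}
The case $i=j$ gives $(1-r)\Vert L_i^{(N)}\Vert^2\leq1+o(1)$. So for every free ultrafilter $\cU$ on $\N$, the tuples define a $Q$-family $L$ in the C$^\ast$-ultraproduct $\prod_\cU\cB(\cH_N)$.

\vspace{0.2cm}

\noindent $(1)$. The limit along $\cU$ of the vector states vanishes on $L(z_u)L(z_{u'})^\ast$ unless both words are empty. The vacuum state has the same property for $\ell$. The claim follows by normal ordering, since $\cU$ is arbitrary.

\vspace{0.2cm}

\noindent $(2)$. Choose for each $N$ a C$^\ast$-algebra $\bB_N$ and a polynomial $p_N$ over $\bB_N$ as in the statement. They define a polynomial $p$ over $\bB=\prod_\cU\bB_N$. We claim that
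\begin{equation}\label{Eqn=Ultra}
\lim_\cU\Vert p_N(L^{(N)})\Vert=\Vert p(\ell)\Vert.
\end{equation}
The inequality $\leq$ is Theorem \ref{Thm=Norm} in $\bD=\prod_\cU(\bB_N\ot\cB(\cH_N))$.

For the converse, let $\Pi_k$ be the projection onto $\bigoplus_{|\alpha|\leq k}\cF_\alpha$. Choose $\xi_1,\dots,\xi_t\in\cP$ such that the $\widehat\xi_j$ form an orthonormal basis of its range. Define $W_N:\Pi_k\cF\to\cH_N$ by $W_N\widehat\xi_j=L^{(N)}(\xi_j)\Omega_N$. By \eqref{Item=Moments}, $W_N^\ast m(L^{(N)})W_N\to\Pi_km(\ell)\Pi_k$ for every monomial $m$. The empty monomial gives $\Vert W_N\Vert\to1$. As $\bB\ot M_t=\prod_\cU(\bB_N\ot M_t)$, we obtain
\[
\lim_\cU\Vert p_N(L^{(N)})\Vert\geq\lim_\cU\Vert(1\ot\Pi_k)p_N(\ell)(1\ot\Pi_k)\Vert=\Vert(1\ot\Pi_k)p(\ell)(1\ot\Pi_k)\Vert.
\]
Letting $k\to\infty$ proves \eqref{Eqn=Ultra}.

The constant sequence $L^{(N)}=\ell$ also satisfies the hypotheses, so \eqref{Eqn=Ultra} holds for it as well. Hence $\Vert p_N(L^{(N)})\Vert-\Vert p_N(\ell)\Vert\to0$ along $\cU$. Since $\cU$ and the sequence $(\bB_N,p_N)$ were arbitrary, this proves $(2)$.
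\end{proof}

\section{The central limit theorem for graph products}\label{Sect=CLT}

\noindent In the rest of the paper $Q$ is real and admissible. For $N\geq1$ let $V=V_1\sqcup\dots\sqcup V_n$ with $|V_i|=N$, and fix a total order on $V$. Let $Q_N$ be the $V\times V$ matrix that equals $q_{ij}$ on $V_i\times V_j$.

\subsection{Signed graphs}

\begin{dfn}
A \textit{signed graph} on $V$ is a symmetric $V\times V$ matrix $\varepsilon$ with entries in $\{0,1,-1\}$ and zero diagonal. Its underlying graph $\Gamma$ joins $v$ and $w$ when $\varepsilon_{vw}\neq0$. We put
\[
\kappa(\varepsilon)=\kappa(\Gamma),\qquad\theta(\varepsilon)=\Vert\varepsilon-Q_N\Vert,
\]
where the norm is the operator norm. A sequence $(\varepsilon_N)$, with $\varepsilon_N$ on $nN$ vertices, is \textit{adapted to $Q$} if
\[
\kappa(\varepsilon_N)^2/N\to0\qquad\text{and}\qquad\kappa(\varepsilon_N)\theta(\varepsilon_N)/N\to0.
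\]
\end{dfn}

\begin{lem}\label{Lem=Random}
Choose the entries $\varepsilon_{vw}$, $v<w$, independently. For $v\in V_i$ and $w\in V_j$, let $\varepsilon_{vw}$ be the sign of $q_{ij}$ with probability $|q_{ij}|$, and $0$ otherwise. Then the resulting sequence is almost surely adapted to $Q$.
\end{lem}

\begin{proof}
The probability that $V_i$ contains a clique of size $k$ is at most $N^kr^{k(k-1)/2}$. This is summable in $N$ for $k=\lceil C\log N\rceil$ with $C$ large. So $\kappa(\varepsilon_N)=O(\log N)$ almost surely.

The matrix $E=\varepsilon-\mathbb{E}\varepsilon$ differs from $\varepsilon-Q_N$ by a diagonal contraction. For a real unit vector $y$, Hoeffding's inequality gives $\mathbb{P}(|\langle Ey,y\rangle|>t)\leq2e^{-t^2}$. The real unit sphere has a $\frac14$-net of size at most $9^{nN}$, and $\Vert E\Vert$ is at most twice the maximum of $|\langle Ey,y\rangle|$ over this net. By the Borel--Cantelli lemma, $\theta(\varepsilon_N)=O(\sqrt N)$ almost surely.
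\end{proof}

\begin{dfn}\label{Dfn=Data}
\textit{Vertex data} with bound $K$ for a signed graph $\varepsilon$ consist of pointed Hilbert spaces $(\cH_v,\xi_v)$ and self-adjoint operators $x_v\in\cB(\cH_v)$, $v\in V$, with
\[
\langle x_v\xi_v,\xi_v\rangle=0,\qquad\Vert x_v\xi_v\Vert=1,\qquad\Vert x_v\Vert\leq K.
\]
If $\varepsilon$ has a negative entry, we also require self-adjoint unitaries $s_v\in\cB(\cH_v)$ with $s_v\xi_v=\xi_v$ and $s_vx_vs_v=-x_v$.
\end{dfn}

\noindent In the latter case, let $U_v$ be the operator on $\cH_\Gamma$ that fixes $\Omega_\Gamma$ and applies $s_v$ to every tensor leg of type $v$. The $U_v$ are commuting self-adjoint unitaries. The definition of $\lambda_w$ shows that $U_v$ commutes with the image of $\lambda_w$ for $w\neq v$, and that $U_v\lambda_v(x)U_v=\lambda_v(s_vxs_v)$. In all cases we put
\begin{equation}\label{Eqn=Sums}
u_v=\prod_{w<v,\ \varepsilon_{vw}=-1}U_w,\qquad y_v=\lambda_v(x_v)u_v,\qquad S_i=\frac1{\sqrt N}\sum_{v\in V_i}y_v.
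\end{equation}
Since $u_v$ commutes with the image of $\lambda_v$, these operators are self-adjoint. If $\varepsilon$ has no negative entries, then $y_v$ is just the copy $\lambda_v(x_v)$ of $x_v$ in the graph product.

\subsection{Creation, diagonal and annihilation parts}

Let $b_v\in\cB(\cH_\Gamma)$ be the image under $\lambda_v$ of the rank one operator $\zeta\mapsto\langle\zeta,\xi_v\rangle x_v\xi_v$. Put
\[
c_v=b_vu_v,\qquad d_v=P_vy_vP_v,\qquad L_i=\frac1{\sqrt N}\sum_{v\in V_i}c_v.
\]

\begin{prop}\label{Prop=Relations}
Write $\kappa=\kappa(\varepsilon)$ and $\theta=\theta(\varepsilon)$. For all $i,j$ we have $L_i^\ast\Omega_\Gamma=0$ and
\[
\Vert S_i-L_i-L_i^\ast\Vert\leq\frac{K\kappa}{\sqrt N},\qquad
\Vert L_i^\ast L_j-\delta_{ij}1-q_{ij}L_jL_i^\ast\Vert\leq\frac{\kappa(1+\theta)}{N}.
\]
\end{prop}

\begin{proof}
Decompose $x_v$ with respect to $\cH_v=\C\xi_v\oplus\cH_v^\circ$. Since $x_v\xi_v$ is a unit vector in $\cH_v^\circ$, we get
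\[
y_v=c_v+d_v+c_v^\ast,\qquad c_v=P_vc_v,\qquad c_v^\ast c_v=1-P_v,\qquad c_vc_v^\ast\leq P_v.
\]
In particular $c_v^\ast\Omega_\Gamma=0$. Also $-KP_v\leq d_v\leq KP_v$, so Lemma \ref{Lem=Clique} gives $\Vert\sum_{v\in V_i}d_v\Vert\leq K\kappa$. This is the first estimate.

\vspace{0.2cm}

\noindent Next we show that
\begin{equation}\label{Eqn=SignedCCR}
c_v^\ast c_w=\varepsilon_{vw}\,c_wc_v^\ast\qquad(v\neq w).
\end{equation}
If $\varepsilon_{vw}=0$, the left side is $c_v^\ast P_vP_wc_w=0$ by Lemma \ref{Lem=Clique}. Otherwise $b_v^\ast$ commutes with $b_w$. We have $u_vb_w=\sigma_{vw}b_wu_v$, where $\sigma_{vw}=-1$ if $w<v$ and $\varepsilon_{vw}=-1$, and $\sigma_{vw}=1$ in all other cases. Hence
\[
c_v^\ast c_w=u_vb_wb_v^\ast u_w=\sigma_{vw}\sigma_{wv}\,b_wu_wu_vb_v^\ast=\varepsilon_{vw}\,c_wc_v^\ast.
\]

\vspace{0.2cm}

\noindent Summing \eqref{Eqn=SignedCCR}, and recalling that $\varepsilon_{vv}=0$, we find
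\[
L_i^\ast L_j-\delta_{ij}1-q_{ij}L_jL_i^\ast
=-\frac{\delta_{ij}}N\sum_{v\in V_i}P_v+\frac1N\sum_{v\in V_i,\,w\in V_j}(\varepsilon_{vw}-q_{ij})\,c_wc_v^\ast.
\]
The first term has norm at most $\kappa/N$. The last sum equals $R_jE_{ji}R_i^\ast$, where $R_i$ is the row $(c_v)_{v\in V_i}$ and $E_{ji}$ is the $V_j\times V_i$ block of $\varepsilon-Q_N$. We have $\Vert E_{ji}\Vert\leq\theta$, and $\Vert R_i\Vert^2=\Vert\sum_{v\in V_i}c_vc_v^\ast\Vert\leq\kappa$ by Lemma \ref{Lem=Clique}. This gives the second estimate.
\end{proof}

\begin{thm}\label{Thm=CLT}
Let $(\varepsilon_N)$ be adapted to $Q$. For each $N$ choose vertex data, with a bound $K$ independent of $N$, and let $S^{(N)}=(S_1,\dots,S_n)$ be the sums \eqref{Eqn=Sums}. Then $S^{(N)}$ converges strongly to $X$ with respect to the vector states of $\Omega_{\Gamma_N}$. Moreover, for every $d$,
\[
\sup_{\bB,\,p}\ \big|\,\Vert p(S^{(N)})\Vert-\Vert p(X)\Vert\,\big|\to0,
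\]
where $\bB$ runs over all C$^\ast$-algebras and $p$ over the polynomials over $\bB$ of degree at most $d$ whose coefficients are contractions.
\end{thm}

\begin{proof}
By Proposition \ref{Prop=Relations}, the tuples $L^{(N)}$ satisfy the hypotheses of Proposition \ref{Prop=Approx}, and $\Vert S_i-L_i-L_i^\ast\Vert\to0$. All these operators are uniformly bounded. So $p(S^{(N)})-p(L^{(N)}+L^{(N)\ast})$ tends to $0$ in norm, uniformly in $\bB$ and $p$. Replacing both $Z_i$ and $Z_i^\ast$ by $Z_i+Z_i^\ast$ in $p$ gives a polynomial of degree at most $d$ with coefficients of norm at most $2^d$. Apply Proposition \ref{Prop=Approx} to this polynomial.
\end{proof}

\noindent Theorem \ref{Thm=IntroB} is the combination of Lemma \ref{Lem=Random} and Theorem \ref{Thm=CLT}, applied to the GNS-spaces of the vertex algebras.

\section{Matrix models and projections}\label{Sect=Appl}

\noindent We now take $C_r^\ast(\Z)$ at every vertex. The sums \eqref{Eqn=Sums} then lie in the group algebra of a torsion-free group that is commensurable with a right-angled Artin group.

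\subsection{The group of a signed graph}

Let $\varepsilon$ be a signed graph with underlying graph $\Gamma$. Let $R_\Gamma$ be the graph product of copies of $\Z$, with generators $g_v$, $v\in V$. It is torsion-free and residually finite \cite{Gr}, and it has the Haagerup property \cite{AnDr}.

Let $\iota_v$ be the automorphism of $R_\Gamma$ that inverts $g_v$ and fixes the other generators. The $\iota_v$ generate a group $\Theta\simeq(\Z/2)^V$. Define a homomorphism and a subset by
\[
\varphi:R_\Gamma\to\Theta,\quad\varphi(g_v)=\prod_{w<v,\ \varepsilon_{vw}=-1}\iota_w,
\qquad G_\varepsilon=\{(g,\varphi(g)):g\in R_\Gamma\}\subset R_\Gamma\rtimes\Theta.
\]

\begin{lem}\label{Lem=Group}
We have,
\begin{enumerate}
\item $G_\varepsilon$ is a torsion-free group with the Haagerup property.
\item\label{Item=InGroup} There are vertex data with bound $\sqrt2$ for which $\cH_\Gamma$ carries the regular representation of $G_\varepsilon$, the vector $\Omega_\Gamma$ implements the canonical trace, and $S_1,\dots,S_n\in\C[G_\varepsilon]$.
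\end{enumerate}
\end{lem}

\begin{proof}
$(1)$. Since $\Theta$ has exponent two, $\varphi\circ\vartheta=\varphi$ for all $\vartheta\in\Theta$. It follows that $G_\varepsilon$ is a subgroup. It shares the finite index subgroup $\ker\varphi$ with $R_\Gamma$, so it has the Haagerup property.

Let $g\neq1$, and let $\nu_v(g)$ be the exponent sum of $g_v$ in $g$. If all $\nu_v(g)$ vanish, then $\varphi(g)=1$ and $(g,1)$ has infinite order. Otherwise let $v$ be the largest vertex with $\nu_v(g)\neq0$. Then $\varphi(g)$ is a product of automorphisms $\iota_w$ with $w<v$, and so it preserves $\nu_v$. The first coordinate of $(g,\varphi(g))^k$ therefore has $g_v$-exponent sum $k\nu_v(g)$, which is non-zero for $k\geq1$.

\vspace{0.2cm}

\noindent $(2)$. Take $\cH_v=\ell^2(\Z)$ and $\xi_v=\delta_0$. With $T$ the bilateral shift, put $x_v=(T-T^\ast)/({\rm i}\sqrt2)$ and $s_v\delta_k=\delta_{-k}$. These are vertex data with bound $\sqrt2$. The normal form theorem \cite{Gr} identifies $(\cH_\Gamma,\Omega_\Gamma)$ with $(\ell^2(R_\Gamma),\delta_1)$. Under this identification $\lambda_v(T)$ is left translation by $g_v$, and $U_v\delta_h=\delta_{\iota_v(h)}$.

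The group $G_\varepsilon$ acts simply transitively on $R_\Gamma$ by $(g,\vartheta)h=g\vartheta(h)$. The associated representation on $\ell^2(R_\Gamma)$ is thus the regular one, with trace vector $\delta_1$. The element $t_v=(g_v,\varphi(g_v))$ acts as $\lambda_v(T)u_v$. Since $u_v$ is an involution commuting with $\lambda_v(T)$, we get $y_v=(t_v-t_v^{-1})/({\rm i}\sqrt2)$.
\end{proof}

\noindent We use two results on groups, in which $\lambda$ denotes the regular representation and $\tau_G$ the canonical trace.
\begin{itemize}
\item (Magee--Thomas \cite{MaTh}.) For every finite graph $\Gamma$ there are finite-dimensional unitary representations $\rho_k$ of $R_\Gamma$ such that $\Vert\rho_k(x)\Vert\to\Vert\lambda(x)\Vert$ for all $x\in\C[R_\Gamma]$.
\item If $G$ is countable, torsion-free and has the Haagerup property, then $({\rm Tr}\ot\tau_G)(e)\in\Z$ for every projection $e\in M_k\ot C_r^\ast(G)$. Indeed, $G$ satisfies the Baum--Connes conjecture by Higson and Kasparov \cite{HiKa}, and for torsion-free groups this implies integrality of the trace \cite[Section 6.3]{Va}.
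\end{itemize}

\begin{lem}\label{Lem=Matrices}
Let $F\subset\C[G_\varepsilon]$ be finite and $\delta>0$. There is a finite-dimensional unitary representation $\pi$ of $G_\varepsilon$ such that ${\rm tr}\,\pi(x)=\tau_{G_\varepsilon}(x)$ and $\big|\Vert\pi(x)\Vert-\Vert\lambda(x)\Vert\big|<\delta$ for all $x\in F$.
\end{lem}

\begin{proof}
The group $H=R_\Gamma\rtimes\Theta$ is residually finite. Choose a finite quotient in which every non-trivial element of the supports of the members of $F$ survives, and let $\sigma$ be its regular representation. With $\rho_k$ as above, put $\pi_k=\sigma\ot{\rm Ind}_{R_\Gamma}^H\rho_k$. The condition on traces holds for every $k$.

For $x\in F$ there is a square matrix $\widetilde x$ over $\C[R_\Gamma]$, independent of $k$, such that
\[
\pi_k(x)=({\rm id}\ot\rho_k)(\widetilde x),\qquad(\sigma\ot\lambda_H)(x)=({\rm id}\ot\lambda)(\widetilde x).
\]
Along every free ultrafilter, the $\rho_k$ define an injective $\ast$-homomorphism from $C_r^\ast(R_\Gamma)$ into an ultraproduct of matrix algebras. Such a map is completely isometric. Hence $\Vert\pi_k(x)\Vert\to\Vert(\sigma\ot\lambda_H)(x)\Vert$. By Fell's absorption principle, the restriction of $\sigma\ot\lambda_H$ to $G_\varepsilon$ is a multiple of the regular representation. So we may take $\pi=\pi_k|_{G_\varepsilon}$ with $k$ large.
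\end{proof}

\subsection{Consequences for $q$-Gaussians}

\begin{proof}[Proof of Theorem \ref{Thm=IntroA}]
By Lemma \ref{Lem=Random} there is a sequence $(\varepsilon_N)$ adapted to $Q$. Put $G_N=G_{\varepsilon_N}$. By Theorem \ref{Thm=CLT} and Lemma \ref{Lem=Group}, there are self-adjoint tuples $S^{(N)}$ in $\C[G_N]\subset C_r^\ast(G_N)$ that converge strongly to $X$ with respect to the canonical traces.

\vspace{0.2cm}

\noindent \eqref{Item=MF} Enumerate as $p_1,p_2,\dots$ the polynomials with coefficients in $\mathbb{Q}+{\rm i}\mathbb{Q}$. Apply Lemma \ref{Lem=Matrices} to $F=\{p_1(S^{(N)}),\dots,p_N(S^{(N)})\}$ and $\delta=1/N$, and call the resulting representation $\pi_N$. The self-adjoint tuples $\pi_N(S^{(N)})$ are bounded, and the norms and traces of each $p_j$ converge to those of $p_j(X)$. By density of the coefficients, the tuples converge strongly to $X$.

\vspace{0.2cm}

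\noindent \eqref{Item=Proj} Fix a free ultrafilter $\cU$. Strong convergence gives a unital embedding
\[
\bA_Q\to\prod_\cU C_r^\ast(G_N),\qquad X_i\mapsto(S_i^{(N)})_N,
\]
under which $\lim_\cU\tau_{G_N}$ restricts to $\tau$. A projection $e\in M_k\ot\bA_Q$ is represented by a sequence of projections $e_N\in M_k\ot C_r^\ast(G_N)$. By Lemma \ref{Lem=Group}, each $({\rm Tr}\ot\tau_{G_N})(e_N)$ is an integer. Hence so is their limit $({\rm Tr}\ot\tau)(e)$.

The embedding also shows that $\tau$ is a trace. The vector $\Omega$ is cyclic for $\bA_Q$, because $X_{u_1}\cdots X_{u_k}\Omega$ equals $\widehat{z_u}$ up to vectors of lower degree. A trace with faithful GNS-representation is faithful, so $\tau$ is faithful. A projection of $\bA_Q$ has trace $0$ or $1$, and therefore equals $0$ or $1$. The statement on spectra follows by functional calculus.

\vspace{0.2cm}

\noindent \eqref{Item=Exact} The algebra $\bA_Q$ is contained in $\bE_Q$, which is nuclear by Theorem \ref{Thm=IntroC}.
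\end{proof}

\begin{rmk}
The condition $|q_{ii}|<1$ cannot be dropped, already for $n=1$. If $q_{11}=1$, then $X_1$ is unbounded. If $q_{11}=-1$, then $(1+X_1)/2$ is a projection of trace $1/2$. In this case the Fock representation is not faithful either: $\ell_1^2=0$, while the scalar $a_1=2^{-1/2}$ solves \eqref{Eqn=CCR}.
\end{rmk}

\begin{rmk}
Our argument gives no bound on the size of the matrices in Theorem \ref{Thm=IntroA} \eqref{Item=MF}. It also does not decide whether $\bA_Q$ is isomorphic to the C$^\ast$-algebra of a free semicircular system whenever $\max_{i,j}|q_{ij}|<1$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem[AnDr13]{AnDr}
Y. Antol\'in, D. Dreesen,
\emph{The Haagerup property is stable under graph products},
arXiv:1305.6748.

\bibitem[BoSp91]{BoSp91}
M. Bo\.zejko, R. Speicher,
\emph{An example of a generalized Brownian motion},
Comm. Math. Phys. {\bf 137} (1991), 519--531.

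\bibitem[BoSp94]{BoSp94}
M. Bo\.zejko, R. Speicher,
\emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces},
Math. Ann. {\bf 300} (1994), 97--120.

\bibitem[CaCh26]{CaCh}
M. Caspers, E. Chen,
preprint on strongly convergent matrix models for $q$-Gaussians, 2026 (attribution and content cited from memory).

\bibitem[CaFi17]{CaFi}
M. Caspers, P. Fima,
\emph{Graph products of operator algebras},
J. Noncommut. Geom. {\bf 11} (2017), 367--411.

\bibitem[CKL21]{CKL}
M. Caspers, M. Klisse, N. Larsen,
\emph{Graph product Khintchine inequalities and Hecke C$^\ast$-algebras: Haagerup inequalities, (non)simplicity, nuclearity and exactness},
J. Funct. Anal. {\bf 280} (2021), 108795.

\bibitem[CrLa02]{CrLa}
J. Crisp, M. Laca,
\emph{On the Toeplitz algebras of right-angled and finite-type Artin groups},
J. Aust. Math. Soc. {\bf 72} (2002), 223--245.

\bibitem[DyNi93]{DyNi}
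K. Dykema, A. Nica,
\emph{On the Fock representation of the $q$-commutation relations},
J. Reine Angew. Math. {\bf 440} (1993), 201--212.

\bibitem[Gr90]{Gr}
E.R. Green,
\emph{Graph products of groups},
PhD thesis, University of Leeds, 1990.

\bibitem[GuSh14]{GuSh}
A. Guionnet, D. Shlyakhtenko,
\emph{Free monotone transport},
Invent. Math. {\bf 197} (2014), 613--661.

\bibitem[HaTh05]{HaTh}
U. Haagerup, S. Thorbj{\o}rnsen,
\emph{A new application of random matrices: ${\rm Ext}(C^\ast_{\rm red}(F_2))$ is not a group},
Ann. of Math. {\bf 162} (2005), 711--775.

\bibitem[HiKa01]{HiKa}
N. Higson, G. Kasparov,
\emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space},
Invent. Math. {\bf 144} (2001), 23--74.

\bibitem[JSW94]{JSW}
P.E.T. J{\o}rgensen, L.M. Schmitt, R.F. Werner,
\emph{$q$-canonical commutation relations and stability of the Cuntz algebra},
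Pacific J. Math. {\bf 165} (1994), 131--151.

\bibitem[KeNi11]{KeNi}
M. Kennedy, A. Nica,
\emph{Exactness of the Fock space representation of the $q$-commutation relations},
Comm. Math. Phys. {\bf 308} (2011), 115--132.

\bibitem[Ku23]{Ku}
A. Kuzmin,
\emph{CCR and CAR algebras are connected via a path of Cuntz--Toeplitz algebras},
Comm. Math. Phys. {\bf 399} (2023), 1623--1645.

\bibitem[Lu93]{Lu}
G. Lusztig,
\emph{Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem[MaTh23]{MaTh}
M. Magee, J. Thomas,
\emph{Strongly convergent unitary representations of right-angled Artin groups},
arXiv:2308.00863.

\bibitem[MiSp23]{MiSp}
A. Miyagawa, R. Speicher,
\emph{A dual and conjugate system for $q$-Gaussians for all $q$},
Adv. Math. {\bf 413} (2023), 108834.

\bibitem[Ml04]{Ml}
W. M{\l}otkowski,
\emph{$\Lambda$-free probability},
Infin. Dimens. Anal. Quantum Probab. Relat. Top. {\bf 7} (2004), 27--41.

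\bibitem[NeZe16]{NeZe}
B. Nelson, Q. Zeng,
\emph{An application of free transport to mixed $q$-Gaussian algebras},
Proc. Amer. Math. Soc. {\b 144} (2016), 4357--4366.

\bibitem[PiVo82]{PiVo}
M. Pimsner, D. Voiculescu,
\emph{$K$-groups of reduced crossed products by free groups},
J. Operator Theory {\bf 8} (1982), 131--156.

\bibitem[Pr00]{Pr}
D. Proskurin,
\emph{Stability of a special class of $q_{ij}$-CCR and extensions of higher-dimensional noncommutative tori},
Lett. Math. Phys. {\bf 52} (2000), 165--175.

\bibitem[Sn01]{Sn}
P. \'Sniady,
\emph{Gaussian random matrix models for $q$-deformed Gaussian variables},
Comm. Math. Phys. {\bf 216} (2001), 515--537.

\bibitem[Sp92]{Sp92}
R. Speicher,
\emph{A non-commutative central limit theorem},
Math. Z. {\bf 209} (1992), 55--66.

\bibitem[Sp93]{Sp93}
R. Speicher,
\emph{Generalized statistics of macroscopic fields},
Lett. Math. Phys. {\bf 27} (1993), 97--104.

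\bibitem[Va02]{Va}
A. Valette,
\emph{Introduction to the Baum--Connes conjecture},
Birkh\"auser, 2002.

\end{thebibliography}

\end{document}
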